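# A noncommutative Carleson theorem for arbitrary Vilenkin systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hong and Zhao proved that the partial sums $S_n$ of noncommutative Vilenkin–Fourier series are of weak type $(1,1)$ and strong type $(p,p)$, uniformly in $n$ and in the Vilenkin system. For $2<p<4$ we move the supremum over $n$ inside the norm, for every system, bounded or not. Hence the Vilenkin–Fourier series of every $f\in L_p(\mathcal R)$, $p>2$, converges bilaterally almost uniformly. For bounded systems we also reach $L_2$ and strengthen the weak $(1,1)$ inequality. For scalar functions we prove almost everywhere convergence in $L_2$ for all systems.

## 1. Introduction

Let $\mathbf m=(m_k)_{k\ge0}$ be any sequence of integers $m_k\ge2$. Put $G=\prod_k\mathbb Z_{m_k}$, $M_0=1$, $M_{k+1}=m_kM_k$ and $\chi_k(x)=e^{2\pi\mathrm ix_k/m_k}$. For $n=\sum n_kM_k$ with $0\le n_k<m_k$, let $\phi_n=\prod_k\chi_k^{n_k}$. Throughout, $(\mathcal A,\varphi)$ is one of the following algebras with its trace.

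- $L_\infty(G)\bar\otimes\mathcal M$, where $(\mathcal M,\tau)$ is a semifinite von Neumann algebra. Here $S_nf=\sum_{j<n}\hat f(j)\phi_j$.
- The hyperfinite factor $\mathcal R=\bigotimes_k\mathbb M_{m_k}$. Here $S_nf=\sum_{j<n}\varphi(fV_j^*)V_j$, where $(V_j)$ is the Vilenkin system of tensor products of clock and shift matrices [HZ, §5].

The map $\gamma(V_j)=\phi_j\otimes V_j$ embeds $\mathcal R$ into an algebra of the first kind, built on the sequence $(m_0,m_0,m_1,m_1,\dots)$. It is a trace-preserving normal $*$-homomorphism, and $\gamma S_n=S_n\gamma$ [JLZZ], [HZ, §5].

The noncommutative maximal norm of Pisier and Junge [J] is
$$\|(x_n)\|_{L_p(\ell_\infty)}=\inf\Big\{\|a\|_{2p}\,\sup_n\|y_n\|_\infty\,\|b\|_{2p}:\ x_n=ay_nb\Big\}.$$
In a commutative algebra it equals $\|\sup_n|x_n|\|_p$. We say $x_n\to x$ *bilaterally almost uniformly* (b.a.u.) if $\|e(x_n-x)e\|_\infty\to0$ for projections $e$ with $\varphi(1-e)$ arbitrarily small.

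### Previous results

Hong and Zhao [HZ] proved that, for all $\mathbf m$,
$$\sup_n\|S_nf\|_{1,\infty}\le C\|f\|_1,\qquad \sup_n\|S_nf\|_p\le C_p\|f\|_p\quad(1<p<\infty).\tag{1}$$
The scalar case is due to Young [Y]. The second inequality, with a worse constant, is due to Dodds, Ferleger, de Pagter and Sukochev [DFPS]. Chen and Hong [CH] extended it to UMD spaces.

Much less is known about maximal inequalities.

- Noncommutative maximal inequalities are known for summation methods such as Cesàro means [HWW, JLZZ]. I know of none for the full sequence $(S_n)$, even for the Walsh or the trigonometric system.
- The Carleson–Hunt theorem [C, H] holds for scalar functions when $\mathbf m$ is bounded [G]. For unbounded $\mathbf m$, even scalar almost everywhere convergence is recorded as open in [DHW].
- The Banach-valued Carleson theorems for the circle and for bounded systems [HL, CJOW, U] control $\sup_n\|S_nf(x)\|_{L_p(\mathcal M)}$. For $f=\gamma(h)$ this is just $\sup_n\|S_nh\|_p$, so these maximal estimates give nothing beyond (1) in $\mathcal R$.

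### New results

**Theorem A.** *Let $2<p<4$. For every $\mathbf m$ and every $f\in L_p(\mathcal A)$,*
$$\|(S_nf)_n\|_{L_p(\ell_\infty)}\le C_p\|f\|_p,$$
*where $C_p$ depends only on $p$, and $S_nf\to f$ b.a.u. The same holds for trigonometric partial sums in $L_\infty(\mathbb T)\bar\otimes\mathcal M$.*

When the trace is finite, as in $\mathcal R$, convergence follows for all $p>2$.

**Theorem B.** *Suppose $K=\sup_km_k<\infty$.*

*(i) For every finite sequence $(f_n)$ in $L_1(\mathcal A)$,*
$$\Big\|\sum_nS_nf_n\Big\|_{1,\infty}\le C_K\sum_n\|f_n\|_1.$$

*(ii) For $f\in L_2(\mathcal A)$ and $\lambda>0$ there is a projection $e$ with $\sup_n\|e(S_nf)e\|_\infty\le\lambda$ and $\varphi(1-e)\le C_K\lambda^{-2}\|f\|_2^2$. Moreover $S_nf\to f$ b.a.u.*

The first inequality in (1) is the one-term case of (i). It does not imply (i), since $L_{1,\infty}$ is not normable.

**Theorem C.** *For every $\mathbf m$ and every scalar $f\in L_2(G)$,*
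$$|\{\sup_n|S_nf|>\lambda\}|\le C\lambda^{-2}\|f\|_2^2$$
*with an absolute constant, and $S_nf\to f$ almost everywhere.*

I do not prove the strong maximal inequality outside $2<p<4$, nor Theorem B for unbounded $\mathbf m$.

### Method

We use a Bellman function in the sense of Burkholder and Nazarov–Treil [NT]. On the circle, we merge frequency intervals at random and bound the Carleson form by the increments of a few convex trace functions (§3). This bound passes to cyclic groups (§4). The increments then telescope over the digits of $G$ (§5). Related telescoping arguments appear in [K] and [CJOW]. Theorems A and B do not use the classical Carleson theorem.

## 2. Trace inequalities

Fix $2<p<4$ and put $q=p/(p-1)$ and $r=p/2$. Both lie in $(1,2)$. Implicit constants depend only on $p$. In §§2–4, $\tau$ is finite and all operators are bounded. Matrices over $\mathcal M$ carry the trace $\mathrm{Tr}\otimes\tau$, also written $\tau$.

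Let $\mathsf L_A,\mathsf R_A$ denote left and right multiplication on $L_2(\mathcal M)$. For self-adjoint $A,B$, let $\pi_{A,B}$ be the joint spectral measure of $(\mathsf L_A,\mathsf R_B)$ at the vector $1$. It is positive, and $\int u(\alpha)v(\beta)\,d\pi_{A,B}=\tau(u(A)v(B))$.

Let $\ell(x)=x-\log(1+x)$. For $s\in\{q,r\}$,
$$x^s=c_s\int_0^\infty\ell(x/\lambda)\lambda^{s-1}\,d\lambda.\tag{2}$$
For $\Phi=\ell$ or $\Phi(x)=x^s$, and $A,B\ge0$, put
$$\begin{aligned}\Delta_\Phi(A,B)&=\tau[\Phi(A+B)-\Phi(A)-\Phi(B)],\\ d_\Phi(A,B)&=\tau[\Phi(A)-\Phi(B)-\Phi'(B)(A-B)],\\ N_s(X,A)&=\langle X,(\mathsf L_A+\mathsf R_A)^{s-2}X\rangle\in[0,\infty].\end{aligned}$$
We write $\Delta_s,d_s$ when $\Phi(x)=x^s$.

**Lemma 1.**

(a) *$\Delta_\Phi$ is nonnegative, and is increasing and concave in each variable separately. In particular $\Delta_\Phi(cA,B)\le c\Delta_\Phi(A,B)$ for $c\ge1$.*

(b) *$0\le d_\Phi(A+A',B+B')\le2d_\Phi(A,B)+2d_\Phi(A',B')$.*

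(c) *$N_s$ is jointly convex and decreases in $A$. Also $d_s(A,B)\approx N_s(A-B,A+B)$.*

(d) *We have*
$$\Delta_\ell(A,B)\gtrsim\int\frac{\alpha\beta\,d\pi_{A,B}}{(1+\alpha)(1+\beta)},\qquad \Delta_s(A,B)\approx\int\alpha\beta(\alpha+\beta)^{s-2}\,d\pi_{A,B}.$$

(e) *$N_s(a^*b+b^*a,\ a^*a+b^*b)\lesssim\Delta_s(aa^*,bb^*)$ for all $a,b\in\mathcal M$.*

*Proof.* Let $H_A(X)$ be the second derivative of $\tau\Phi$ at $A$ in the self-adjoint direction $X$. Noninvertible operators are handled by adding $\varepsilon1$ and letting $\varepsilon\downarrow0$. Taylor's formula gives
$$d_\Phi(A,B)=\int_0^1(1-\theta)H_{\theta A+(1-\theta)B}(A-B)\,d\theta.\tag{3}$$
For $\ell$ we have $H_A(X)=\tau((1+A)^{-1}X(1+A)^{-1}X)$. This is a nonnegative quadratic form that decreases in $A$. By (2), the same is true for powers. This proves (b) and the concavity in (a). The rest of (a) holds because $\Phi'$ is operator monotone and $\Delta_\Phi(0,B)=0$.

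For (c), write
$$N_s(X,A)=\sup_Y\big\{2\operatorname{Re}\langle X,Y\rangle-\langle Y,(\mathsf L_A+\mathsf R_A)^{2-s}Y\rangle\big\},$$
and use that $x^{2-s}$ is operator concave and operator monotone. For $\Phi(x)=x^s$, the form $H_A$ is the function $s(\alpha^{s-1}-\beta^{s-1})/(\alpha-\beta)\approx(\alpha+\beta)^{s-2}$ of $(\mathsf L_A,\mathsf R_A)$. So $H_A(X)\approx N_s(X,A)$. Now apply (3) and
$$\min(\theta,1-\theta)(A+B)\le\theta A+(1-\theta)B\le A+B.$$

Finally, let $\Gamma=\begin{pmatrix}a^*a&a^*b\\b^*a&b^*b\end{pmatrix}$ and let $\Gamma_0$ be its diagonal. Then $0\le\Gamma\le2\Gamma_0$ and $\tau\Phi(\Gamma)=\tau\Phi(aa^*+bb^*)$. Hence
$$\Delta_\Phi(aa^*,bb^*)=d_\Phi(\Gamma,\Gamma_0).$$
For $\ell$ this is at least $\frac18H_{\Gamma_0}(\Gamma-\Gamma_0)$. For powers it is comparable to $N_s(\Gamma-\Gamma_0,\Gamma_0)$. Taking $a=A^{1/2}$ and $b=B^{1/2}$ gives (d). The bound $\Gamma_0\le(a^*a+b^*b)\otimes1_2$ gives (e). ∎

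Write $b\prec g$ if $\begin{pmatrix}g&b\\b^*&g\end{pmatrix}\ge0$. This relation is preserved by sums, averages and compressions. It is also preserved by enlarging $g$ and by multiplying $b$ by a scalar of modulus at most $1$. For $g,\sigma\ge0$ define
$$\Psi(g,\sigma)=\int_0^\infty\tau\ell(\lambda^{1-p}g+\lambda^{-2}\sigma)\,\lambda^{p-1}d\lambda,$$
$$W(g,\sigma)=\int_0^\infty\Delta_\ell(\lambda^{1-p}g,\lambda^{-2}\sigma)\,\lambda^{p-1}d\lambda.$$
By Lemma 1(a),(b) and (2), $\Psi$ is convex and superadditive, and $\Psi(g,\sigma)\lesssim\tau g^q+\tau\sigma^r$.

**Lemma 2.** *If $\nu\prec C\mu$, then for every $h\in\mathcal M$,*
$$|\tau(\nu h)|\lesssim_C N_q(\nu,\mu)+W(\mu,h^*h)+W(\mu,hh^*).$$

*Proof.* Rotate $h$ so that $\tau(\nu h)\ge0$. Replace $\nu,h,\mu$ by $\begin{pmatrix}0&\nu\\\nu^*&0\end{pmatrix}$, $\begin{pmatrix}0&h^*\\h&0\end{pmatrix}$ and $\mu\otimes1_2$. We may then assume $h=h^*$ and $-C\mu\le\nu\le C\mu$.

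Put $a=\mu^{1/(p-1)}$ and $\pi=\pi_{a,|h|}$. Apply Lemma 1(d) and keep only $\alpha+\beta\le\lambda\le2(\alpha+\beta)$. This gives
$$W(\mu,h^2)\gtrsim\int\frac{\alpha^{p-1}\beta^2}{\alpha+\beta}\,d\pi.\tag{4}$$
Let $E_k=1_{[0,2^k]}(a)$, $e_k=E_k-E_{k-1}$, $h_k=h1_{(2^{k-1},2^k]}(|h|)$ and $h_{<k}=\sum_{l<k}h_l$. For each $l$ we have $\nu=E_l\nu E_l+\sum_{k>l}(e_k\nu E_k+E_{k-1}\nu e_k)$. Therefore
$$|\tau(\nu h)|\le C\sum_l\tau(E_l\mu|h_l|)+2\sum_k\|e_k\nu E_k\|_2\|e_kh_{<k}\|_2.$$
The first term is at most $C\int_{\alpha\le2\beta}\alpha^{p-1}\beta\,d\pi$, which (4) controls. The second is at most
$$\sum_k2^{k(2-p)}\|e_k\nu E_k\|_2^2+\sum_k2^{k(p-2)}\tau(e_kh_{<k}^2).$$
The last sum is $\lesssim\int_{\beta\le\alpha}\alpha^{p-2}\beta^2\,d\pi$, which (4) also controls. The projections $\mathsf L_{e_k}\mathsf R_{E_k}$ are mutually orthogonal and commute with $\mathsf L_\mu+\mathsf R_\mu$. That operator is at most $2\cdot2^{k(p-1)}$ on the $k$-th range. Since $(p-1)(q-2)=2-p$, the remaining sum is $\lesssim N_q(\nu,\mu)$. ∎

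## 3. The circle

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\zeta(x)=e^{\mathrm ix}$. Integrals over compact groups are normalized, and a bar over an operator-valued function denotes its mean. For $b\prec g$ put
$$\mathbf B(g,b)=\begin{pmatrix}2g&b\\b^*&2g\end{pmatrix}.$$
Then $\mathbf B(g,e^{\mathrm iy}b)$ is unitarily equivalent to $\mathbf B(g,b)$, and
$$g\otimes1_2\le\mathbf B(g,b)\le3g\otimes1_2,\qquad \mathbf B(g,e^{\mathrm iy}b)\le(1+|y|)\mathbf B(g,b).\tag{5}$$

Let $J\subset\mathbb Z$ be a finite interval. For $j\in J$, let $F_j\in\mathcal M$, and let $b_j\prec g_j$ be piecewise continuous $\mathcal M$-valued functions on $\mathbb T$. Put $\mathbf B_j=\mathbf B(g_j,b_j)$. For $\omega\subset J$ put $f_\omega=\sum_{j\in\omega}F_j\zeta^j$ and $g_\omega=\sum_{j\in\omega}g_j$. The Carleson form is
$$\Lambda_J=\sum_{i,j\in J,\ i<j}\int\tau(b_jF_i)\,\zeta^{i-j}.$$
Define three nonnegative quantities:
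$$\begin{aligned}
D_1&=\int\|f_J\|_p^p-\sum_j\|F_j\|_p^p,\\
D_2&=\int\tau g_J^q-\sum_j\tau\bar g_j^{\,q}+\sum_j\Big(\int\tau\mathbf B_j^q-\tau\bar{\mathbf B}_j^{\,q}\Big),\\
D_3&=\Psi\Big(\bar g_J,\sum_jF_j^*F_j\Big)-\sum_j\Psi(\bar g_j,F_j^*F_j)+(\text{the same with }F_jF_j^*).
\end{aligned}$$

**Proposition 3.** $|\Lambda_J|\lesssim D_1+D_2+D_3$.

By the reflection $(x,j)\mapsto(-x,-j)$, the same bound holds for the form $\Lambda'_J$ summed over $i>j$.

*Proof.* A *gap* is a pair of consecutive elements of $J$. Cut the gaps at independent exponential times of mean $1$. Let $\mathcal P_t$ be the resulting partition of $J$ into intervals at time $t$.

For a gap $\xi$, let $\omega_-$ and $\omega_+$ be the intervals immediately to its left and right at time $t$, after $\xi$ is also cut. They are independent of each other and of the cutting time of $\xi$. We abbreviate $f_{\omega_\pm}$ to $f_\pm$, and likewise for other quantities. Put
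$$\mathcal I[Z]=\int_0^\infty e^{-t}\sum_\xi\mathbb E\int_{\mathbb T}Z\,dx\,dt=\int_0^\infty\mathbb E\sum_{\omega\in\mathcal P_t}\sum_{\xi\subset\omega}\int_{\mathbb T}Z\,dx\,dt.$$
The two expressions agree because $\xi$ is uncut with probability $e^{-t}$.

Suppose $\psi_\omega\in C^1(0,\infty)$ has limits at $0$ and $\infty$ for each interval $\omega$. Each uncut gap is cut at rate $1$, so differentiating $\mathbb E\sum_{\omega\in\mathcal P_t}\psi_\omega(t)$ gives
$$\psi_J(0)-\sum_j\psi_{\{j\}}(\infty)=\int_0^\infty\mathbb E\sum_{\omega\in\mathcal P_t}\Big(-\psi_\omega'+\sum_{\xi\subset\omega}(\psi_\omega-\psi_--\psi_+)\Big)dt.\tag{6}$$

Let $\mathsf D$, $P_t$ and $Q_t$ be the Fourier multipliers with symbols $|u|$, $e^{-t|u|}$ and $(1+t^2u^2)^{-1}$. The last two are convolutions over $\mathbb R$ with the probability densities
$$p_t(y)=\frac{t}{\pi(t^2+y^2)},\qquad l_t(y)=\frac{e^{-|y|/t}}{2t}.$$
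Put
$$\mu_\omega=P_tg_\omega,\qquad\nu_\omega=\sum_{j\in\omega}\zeta^{-j}(Q_t-Q_t^2)b_j.$$
Since $l_t+l_t*l_t\le Cp_t$, we have $\nu_\omega\prec C\mu_\omega$.

**Step 1: a representation of $\Lambda_J$.** Let $u=j-i>0$. There are $u$ gaps between $i$ and $j$. For each of them, $\mathbb P(i\in\omega_-,\,j\in\omega_+)=e^{-t(u-1)}$. The number
$$c_0=\int_0^\infty ue^{-tu}\frac{t^2u^2}{(1+t^2u^2)^2}\,dt>0$$
does not depend on $u$. Hence $\mathcal I[\tau(\nu_+f_-)]=c_0\Lambda_J$. By Lemma 2,
$$|\Lambda_J|\lesssim\mathcal I[N_q(\nu_+,\mu_+)]+\mathcal I[W(\mu_+,f_-^*f_-)]+\mathcal I[W(\mu_+,f_-f_-^*)].\tag{7}$$

**Step 2: an almost monotone quantity.** Fix $\kappa,\alpha,\beta\ge0$ and put
$$\sigma_\omega=P_{\kappa t}(f_\omega^*f_\omega),\qquad c_\xi=P_{\kappa t}(f_-^*f_++f_+^*f_-),\qquad\rho_\omega=\alpha P_{(\kappa+1)t}g_\omega+\beta\sigma_\omega.$$
For $\xi\subset\omega$ we have $\sigma_\omega=\sigma_-+\sigma_++c_\xi$. Exactly $|i-j|$ gaps separate $i$ from $j$. This gives the key identity
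$$\sum_{\xi\subset\omega}c_\xi=\mathsf D\sigma_\omega.$$
Apply (6) to $\psi_\omega=\int\tau\Phi(\rho_\omega)$. We have
$$-\psi'_\omega=\int\tau\big[\Phi'(\rho_\omega)\,\mathsf D((\kappa+1)\rho_\omega-\beta\sigma_\omega)\big],$$
$$\psi_\omega-\psi_--\psi_+=\int\big[\Delta_\Phi(\rho_-,\rho_+)+\beta\tau(\Phi'(\rho_\omega)c_\xi)-d_\Phi(\rho_-+\rho_+,\rho_\omega)\big].$$
By the key identity, the terms containing $\Phi'$ add up to $(\kappa+1)\int\tau(\Phi'(\rho_\omega)\mathsf D\rho_\omega)$. This is nonnegative, because $v\mapsto\int\tau\Phi(P_v\rho_\omega)$ is nonincreasing by Jensen's inequality. Using Lemma 1(b) on the last term, we obtain
$$\begin{aligned}\mathcal I[\Delta_\Phi(\rho_-,\rho_+)]\le{}&\int\tau\Phi(\alpha g_J+\beta f_J^*f_J)-\sum_j\tau\Phi(\alpha\bar g_j+\beta F_j^*F_j)\\&+2\,\mathcal I[d_\Phi(\beta\sigma_-+\beta\sigma_+,\beta\sigma_\omega)].\end{aligned}\tag{8}$$

**Step 3: absorbing the error in (8).** Put
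$$\mathsf G_\kappa=\mathcal I[\Delta_r(\sigma_-,\sigma_+)],\qquad\mathsf E_\kappa=\mathcal I[N_r(c_\xi,\sigma_-+\sigma_+)].$$
Since $\sigma_\omega\le2(\sigma_-+\sigma_+)$, Lemma 1(c) gives $\mathsf E_\kappa\approx\mathcal I[d_r(\sigma_-+\sigma_+,\sigma_\omega)]<\infty$. A star on $\mathsf G$ or $\mathsf E$ denotes the version built from $f_\omega f_\omega^*$, to which all the arguments apply equally. We claim that
$$\mathsf E_0+\mathsf E_0^*\lesssim D_1.\tag{9}$$
All constants in this step are independent of $\kappa$. Inequality (8) with $\alpha=0$, $\beta=1$, $\Phi(x)=x^r$, and Lemma 1(e), give respectively
$$\mathsf G_\kappa\le D_1+C\mathsf E_\kappa,\qquad\mathsf E_0^*\lesssim\mathsf G_0.\tag{10}$$

Given $\omega_\pm$ at time $t$, continue cutting for a further time $\kappa t$. Let $\mathbb E'$ be the expectation over these new cuts. Let $f'_\pm$ correspond to the new intervals adjacent to $\xi$. Two indices $i,j\in\omega_\pm$ stay together with probability $e^{-\kappa t|i-j|}$. So $\sigma_\pm$ is the expected sum of $|f_{\omega'}|^2$ over all pieces $\omega'$ of $\omega_\pm$. Thus
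$$\mathbb E'|f'_\pm|^2\le\sigma_\pm,\qquad c_\xi=e^{-\kappa t}\,\mathbb E'\big[(f'_-)^*f'_++(f'_+)^*f'_-\big].$$
By joint convexity and monotonicity of $N_r$, the mean of the $N_r$ term with parameters $(\kappa,t)$ is at most $e^{-2\kappa t}$ times the mean with parameters $(0,(\kappa+1)t)$. By separate concavity and the independence of the two sides,
$$\mathbb E'\Delta_r(|f'_-|^2,|f'_+|^2)\le\Delta_r(\sigma_-,\sigma_+).$$
Changing variables in $t$, with $\kappa=1$ in the second estimate, gives
$$\mathsf E_\kappa\le\frac{\mathsf E_0}{\kappa+1},\qquad\mathsf G_0\le2\mathsf G_1.\tag{11}$$

Next we show that
$$\mathsf G_1\lesssim\kappa^{r-1}\mathsf G_\kappa\qquad(\kappa\ge1).\tag{12}$$
For $A,B\ge0$, the spectral theorem for $(\mathsf L_A,\mathsf R_B)$ and Lemma 1(d) give
$$\inf_{X+Y=1}\big[\tau(X^*AXB^{r-1})+\tau(Y^*A^{r-1}YB)\big]=\int\frac{\alpha\beta\,d\pi_{A,B}}{\alpha^{2-r}+\beta^{2-r}}\approx\Delta_r(A,B),$$
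where $X,Y\in L_2(\mathcal M)$. Fix $x$, and let $A=\sigma_-(x)$ and $B=\sigma_+(x)$. For $|y|\le\kappa t$ put
$$A_y=P_t(|f_-|^2)(x+y),\qquad B_y=P_t(|f_+|^2)(x+y).$$
We have $p_t(\cdot+y)\le3\kappa p_{\kappa t}$, and the average of $p_t(\cdot+y)$ over these $y$ is at most $2\pi p_{\kappa t}$. Hence $A_y^{r-1}\le(3\kappa)^{r-1}A^{r-1}$, and the average of $A_y$ is at most $2\pi A$. The same holds for $B_y$. Use a nearly optimal pair $X,Y$ for $(A,B)$ as a competitor for each $(A_y,B_y)$. It follows that the average of $\Delta_r(A_y,B_y)$ is $\lesssim\kappa^{r-1}\Delta_r(A,B)$. Integration proves (12).

Combining (10)–(12) and their starred versions,
$$\mathsf E_0+\mathsf E_0^*\le C\kappa^{r-1}D_1+C\kappa^{r-2}(\mathsf E_0+\mathsf E_0^*).$$
Since $r<2$, a large $\kappa$ gives (9).

**Step 4: the terms with $W$.** In (8) take $\kappa=0$, $\Phi=\ell$, $\alpha=\lambda^{1-p}$ and $\beta=\lambda^{-2}$. Integrate against $\lambda^{p-1}d\lambda$. Monotonicity of $\Delta_\ell$ and (2) give
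$$\mathcal I[W(\mu_+,f_-^*f_-)]\le\int\Psi(g_J,|f_J|^2)-\sum_j\Psi(\bar g_j,|F_j|^2)+C\mathsf E_0.$$
Let $\Sigma=\sum_j|F_j|^2=\int|f_J|^2$. For a positive function $\rho$ we have $\int\tau\Phi(\rho)-\tau\Phi(\bar\rho)=\int d_\Phi(\rho,\bar\rho)$. So Lemma 1(a),(b) and (2) give
$$\int\Psi(g_J,|f_J|^2)-\Psi(\bar g_J,\Sigma)\lesssim\int d_q(g_J,\bar g_J)+\int d_r(|f_J|^2,\Sigma)\le D_2+D_1.$$
With (9), this bounds the second term of (7) by $C(D_1+D_2+D_3)$. The third term is symmetric.

**Step 5: the term with $N_q$.** Put
$$X_\omega(x,x')=\mathbf B\Big(Q_tg_\omega(x),\ \sum_{j\in\omega}e^{-\mathrm ijx'}Q_tb_j(x)\Big),\qquad\psi_\omega=\int\tau X_\omega(x,x)^q\,dx.$$
Since $t\partial_tQ_t=2(Q_t^2-Q_t)$, we get
$$\begin{aligned}-\tfrac t2\psi'_\omega&=\iint q\,\tau\big[X_\omega(x,x)^{q-1}(X_\omega(x,x)-X_\omega(x+y,x))\big]\,l_t(y)\,dy\,dx\\&=\iint d_q(X_\omega(x+y,x),X_\omega(x,x))\,l_t(y)\,dy\,dx\\&\quad-\iint\big[\tau X_\omega(x,x-y)^q-\tau X_\omega(x,x)^q\big]\,l_t(y)\,dy\,dx.\end{aligned}\tag{13}$$

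In the $d_q$ integral, apply Lemma 1(c) and Jensen's inequality in $y$. The averaged first argument of $N_q$ has upper right entry $-\nu_\omega$. The averaged second argument is at most $C\mu_\omega\otimes1_2$. So this integral is $\gtrsim\int N_q(\nu_\omega,\mu_\omega)$.

For the last integral, we pass from $X_\omega(x,x)$ to $X_\omega(x,x-y)$, up to unitary equivalence, by one move per gap. The move at $\xi$ multiplies by $e^{\mathrm iy}$ all terms $Q_tb_j$ to the right of $\xi$. It changes a sum $X_-+X_+$ into $X_-+X_+'$, where $X'_+$ is unitarily equivalent to $X_+$. By (5) and Lemma 1(a), the trace of the $q$-th power increases by
$$\Delta_q(X_-,X'_+)-\Delta_q(X_-,X_+)\le|y|\,\Delta_q(X_-,X_+)\le18|y|\,\Delta_q(Q_tg_-,Q_tg_+).$$
Now $\int|y|\,l_t(y)\,dy=t$ and $\psi_\omega\ge\psi_-+\psi_+$. Hence (6) gives
$$\begin{aligned}&\int_0^\infty\mathbb E\sum_{\omega\in\mathcal P_t}\int N_q(\nu_\omega,\mu_\omega)\,dx\,\frac{dt}t\\&\qquad\lesssim\Big(\psi_J(0)-\sum_j\tau\bar{\mathbf B}_j^{\,q}\Big)+\mathcal I[\Delta_q(Q_tg_-,Q_tg_+)].\end{aligned}\tag{14}$$

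Formula (13) with all $b_j=0$ shows that $\int\tau(Q_tg_\omega)^q$ is nonincreasing in $t$. Applying (6) to this function bounds the last term of (14) by $D_2$. Next, add the matrices $\mathbf B(g_j,\zeta^{-j}b_j)$ one at a time, and use (5) and Lemma 1(a):
$$\psi_J(0)-\sum_j\int\tau\mathbf B_j^q\le18\sum_j\int\Delta_q\Big(\sum_{i<j}g_i,\ g_j\Big)=18\int\Big(\tau g_J^q-\sum_j\tau g_j^q\Big)\le18D_2.$$
So the right side of (14) is $\lesssim D_2$.

Finally, $\xi$ is cut with probability $1-e^{-t}\ge te^{-t}$, independently of $\omega_+$. Distinct cut gaps give distinct intervals $\omega_+\in\mathcal P_t$. Hence the left side of (14) dominates $\mathcal I[N_q(\nu_+,\mu_+)]$. This bounds the first term of (7). ∎

## 4. Cyclic groups

The usual sampling inequalities lose a constant factor in $\|f\|_p$. We need one that loses only a constant factor in the difference $D_1$.

For $X=u|X|$ put $X^{\langle s\rangle}=u|X|^s$, and let
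$$\delta(X,Y)=\|X\|_p^p-\|Y\|_p^p-p\operatorname{Re}\langle Y^{\langle p-1\rangle},X-Y\rangle.$$

**Lemma 4.** *With $Z=X-Y$,*
$$\delta(X,Y)\approx\|X^{\langle r\rangle}-Y^{\langle r\rangle}\|_2^2\approx\|Z\|_p^p+\tau(|Y|^{p-2}Z^*Z)+\tau(|Y^*|^{p-2}ZZ^*).$$
*Also $\delta(A^{1/2},B^{1/2})\approx d_r(A,B)$ for $A,B\ge0$.*

*Proof.* By passing to off-diagonal $2\times2$ matrices, we may assume $X,Y$ are self-adjoint. For real numbers,
$$\delta(\alpha,\beta)\approx(\alpha^{\langle r\rangle}-\beta^{\langle r\rangle})^2\approx(|\alpha|^{p-2}+|\beta|^{p-2})(\alpha-\beta)^2,$$
and for $\alpha,\beta\ge0$ these are comparable to $d_r(\alpha^2,\beta^2)$. Integration against $\pi_{X,Y}$ gives the first and last assertions. It also gives
$$\delta(X,Y)\approx\tau\big((|X|^{p-2}+|Y|^{p-2})Z^2\big).$$
Clarkson's inequality $\|\frac{X+Y}2\|_p^p+\|\frac Z2\|_p^p\le\frac12(\|X\|_p^p+\|Y\|_p^p)$ [PX] and convexity give $\delta(X,Y)\ge2^{1-p}\|Z\|_p^p$.

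It remains to bound $\tau(|X|^{p-2}Z^2)$. Put $A=Y^2$ and $B=Z^2$. Then $|X|^{p-2}\le2(A+B)^{r-1}$. By convexity and Lemma 1(d),
$$\begin{aligned}r\,\tau((A+B)^{r-1}B)&\le\tau(A+2B)^r-\tau A^r\\&=\Delta_r(A,2B)+2^r\tau B^r\lesssim\tau(A^{r-1}B)+\tau B^r.\qquad∎\end{aligned}$$

View $\mathbb Z_m$ as a subgroup of $\mathbb T$. Take $F_j\in\mathcal M$ and functions $b_j\prec g_j$ on $\mathbb Z_m$, indexed by $j$ modulo $m$. Define $\Lambda,D_1,D_2,D_3$ as in §3, with index set $[0,m)$ and integrals over $\mathbb Z_m$.

We use a standard sampling formula; compare [CH]. Fix $k\in L_1(\mathbb R)$ with $\int k(v)e^{-\mathrm isv}dv=\pi s/\sin\pi s$ for $|s|\le2/3$. Given $h$ on $\mathbb Z_m$, extend it to $\mathbb T$ by its value at the nearest point. Let $h^v$ be this step function translated by $v/m$. Then
$$\hat h(u)=\int_{\mathbb R}k(v)\,\widehat{h^v}(u)\,dv\qquad(|u|\le2m/3).\tag{15}$$
Let $J\subset\mathbb Z$ be an interval of diameter at most $2m/3$, and put $Uh=\sum_{j\in J}\hat h(j)\zeta^j$ on $\mathbb T$. The Riesz projection is bounded on $L_p(\mathbb T;L_p(\mathcal M))$, uniformly in $\mathcal M$ [PX]. After modulating so that $0\in J$, (15) therefore gives $\|Uh\|_p\lesssim\|h\|_p$.

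**Lemma 5.** *For such $J$,*
$$\int_{\mathbb T}\Big\|\sum_{j\in J}F_j\zeta^j\Big\|_p^p-\sum_{j\in J}\|F_j\|_p^p\lesssim D_1.$$

*Proof.* We approximate the $F_j$ by operators with disjoint supports. The device is the square-root measurement of quantum information theory.

Let $T$ and $T'$ be the columns with entries $F_j$ and $F_j^*$, $0\le j<m$. Write their polar decompositions as $V|T|$ and $V'|T'|$. Put $\tilde F_j=V'F_jV^*\in\mathbb M_m(\mathcal M)$. Replacing $F_j$ by $\tilde F_j$ preserves the $L_p$ norm of every linear combination.

Let $e_j$ be the diagonal matrix units, $\mathbb D$ the projection onto diagonal matrices, and $\Gamma=TT^*$. Then $|\tilde F_j|^2=\Gamma^{1/2}e_j\Gamma^{1/2}$. Jensen's inequality gives $\tau(e_j|\tilde F_j|^p)\ge\|e_j\Gamma^{1/2}e_j\|_p^p$. Also $\sum_j\|F_j\|_p^p=\tau(\mathbb D\Gamma)^r\le\tau\Gamma^r$. Hence
$$\begin{aligned}\sum_j\tau((1-e_j)|\tilde F_j|^p)&\le\|\Gamma^{1/2}\|_p^p-\|\mathbb D(\Gamma^{1/2})\|_p^p\le\delta(\Gamma^{1/2},(\mathbb D\Gamma)^{1/2})\\&\approx d_r(\Gamma,\mathbb D\Gamma)=\tau\Big(\sum_j|F_j|^2\Big)^r-\sum_j\|F_j\|_p^p\le D_1.\end{aligned}$$
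The second inequality uses $\delta(X,Y)=\|X\|_p^p-\|\mathbb DX\|_p^p+\delta(\mathbb DX,Y)$ for diagonal $Y$. The last is Jensen's inequality. The same estimate holds for $\tilde F_j^*$.

Define $Y_j$ by $Y_j^{\langle r\rangle}=e_j\tilde F_j^{\langle r\rangle}e_j$. By Lemma 4,
$$\sum_j\delta(\tilde F_j,Y_j)\lesssim\sum_j\tau\big((1-e_j)(|\tilde F_j|^p+|\tilde F_j^*|^p)\big)\lesssim D_1.$$
On $\mathbb Z_m$ put $\tilde f=\sum_j\tilde F_j\zeta^j$ and $y=\sum_jY_j\zeta^j$. The $Y_j$ occupy distinct diagonal entries. So $|y|$ and $|y^*|$ are constant, and $y^{\langle p-1\rangle}=\sum_jY_j^{\langle p-1\rangle}\zeta^j$. Orthogonality gives
$$\int_{\mathbb Z_m}\delta(\tilde f,y)=D_1+\sum_j\delta(\tilde F_j,Y_j)\lesssim D_1.$$
The same identity on $\mathbb T$ bounds the left side of the lemma by $\int_{\mathbb T}\delta(U\tilde f,Uy)$.

It remains to see that $\int_{\mathbb T}\delta(U\tilde f,Uy)\lesssim\int_{\mathbb Z_m}\delta(\tilde f,y)$. Use the three-term expression in Lemma 4. The $L_p$ term is controlled because $U$ is bounded. The other two are controlled by Parseval's identity, since the constant weights satisfy $|Uy|^{p-2}\le|y|^{p-2}$ and $|(Uy)^*|^{p-2}\le|y^*|^{p-2}$. ∎

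Our Bellman function, defined for $b\prec g$, is
$$\mathcal U(g,b,F)=\|F\|_p^p+\tau g^q+\tau\mathbf B(g,b)^q+\Psi(g,F^*F)+\Psi(g,FF^*).$$
It satisfies $0\le\mathcal U\lesssim\tau g^q+\|F\|_p^p$.

**Proposition 6.** *Uniformly in $m$,*
$$|\Lambda|\lesssim\int_{\mathbb Z_m}\mathcal U\Big(\sum_jg_j,\ \sum_j\zeta^{-j}b_j,\ \sum_j\zeta^jF_j\Big)-\sum_j\mathcal U(\bar g_j,\bar b_j,F_j).$$

*Proof.* The right side is at least $D_1+D_2+D_3$. This follows from superadditivity for the term with $\mathbf B$, and from Jensen's inequality for the terms with $\Psi$.

Let $J_a=\mathbb Z\cap[(a-1)m/3,am/3)$ for $a=1,2,3$. With all integrals over $\mathbb Z_m$,
$$\Lambda=\Lambda_{J_1\cup J_2}+\Lambda_{J_2\cup J_3}-\Lambda_{J_2}+\Lambda'_{(J_3-m)\cup J_1}-\Lambda'_{J_3}-\Lambda'_{J_1}.\tag{16}$$
Each index interval has diameter at most $2m/3$. By (15), each term is the integral against $k(v)\,dv$ of the corresponding form on $\mathbb T$ with data $(g_j^v,b_j^v,F_j)$.

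Apply Proposition 3 to these forms. Lemma 5 controls the first quantity. The second and third are unchanged by extension and translation, which preserve the joint distribution of the functions. By superadditivity and Jensen's inequality, they can only decrease when indices are removed. ∎

## 5. Proof of Theorem A

Let $\mathbb E_k=S_{M_k}$ be the conditional expectation given $x_0,\dots,x_{k-1}$. Assume first that $\tau$ is finite. Let $f$ and $b_n\prec g_n$, $0\le n<M_N$, be $\mathcal M$-valued functions of $x_0,\dots,x_{N-1}$. Put $g=\sum_ng_n$.

Let $\Omega_k$ be the partition of $[0,M_N)$ into consecutive intervals of length $M_k$. For $\omega\in\Omega_k$ put $\phi_\omega=\phi_{\min\omega}$. From now on we write
$$X_\omega=(g_\omega,b_\omega,F_\omega)=\Big(\mathbb E_k\sum_{n\in\omega}g_n,\ \ \mathbb E_k\Big(\phi_\omega\sum_{n\in\omega}b_n\Big),\ \ \mathbb E_k(\phi_\omega^{-1}f)\Big).$$
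The part of $f$ with frequencies in $\omega$ is $F_\omega\phi_\omega$.

Let $\omega\in\Omega_{k+1}$ have children $\omega_0,\dots,\omega_{m_k-1}\in\Omega_k$, so that $\phi_{\omega_j}=\phi_\omega\chi_k^j$. Fix $x_0,\dots,x_{k-1}$. Let $\Lambda_\omega$ be the cyclic form in the variable $x_k$ whose $j$-th data are
$$\mathbb E_{k+1}\sum_{n\in\omega_j}g_n,\qquad\mathbb E_{k+1}\Big(\phi_{\omega_j}\sum_{n\in\omega_j}b_n\Big),\qquad F_{\omega_j}.$$
For these data Proposition 6 reads
$$|\Lambda_\omega|\lesssim\mathbb E_k\,\mathcal U(X_\omega)-\sum_j\mathcal U(X_{\omega_j}).\tag{17}$$
Sorting the frequencies below $n$ by the highest digit at which they differ from $n$ gives
$$\sum_n\varphi(b_nS_nf)=\sum_{k<N}\sum_{\omega\in\Omega_{k+1}}\int_G\Lambda_\omega.\tag{18}$$
The bounds (17) telescope. So (18) has modulus at most $C\int\mathcal U(g,\sum_nb_n,f)\lesssim\|g\|_q^q+\|f\|_p^p$. By homogeneity,
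$$\Big|\sum_n\varphi(b_nS_nf)\Big|\le C_p\Big\|\sum_ng_n\Big\|_q\|f\|_p.\tag{19}$$

We use Junge's duality $L_p(\ell_\infty)=L_q(\ell_1)^*$; see [J] and [JX, §2]. It says that $\|(x_n)\|_{L_p(\ell_\infty)}$ is the supremum of $|\sum_n\varphi(b_nx_n)|$ over finite families
$$b_n=\sum_lu_{ln}^*v_{ln},\qquad\Big\|\sum_{l,n}|u_{ln}|^2\Big\|_q\le1,\quad\Big\|\sum_{l,n}|v_{ln}|^2\Big\|_q\le1.$$
Such families satisfy $b_n\prec g_n:=\sum_l(|u_{ln}|^2+|v_{ln}|^2)$. We may approximate $f,u_{ln},v_{ln}$ by functions of finitely many coordinates with values in a finite-trace corner of $\mathcal M$. So (19) holds for these families in every $L_\infty(G)\bar\otimes\mathcal M$, and hence in $\mathcal R$ via $\gamma$. This proves the maximal inequality.

On $\mathbb T$, apply Proposition 3 with $\zeta^jb_j$ in place of $b_j$. Since $D_1+D_2+D_3\lesssim\|g_J\|_q^q+\|f_J\|_p^p$, we get (19) for the one-sided partial sums. A symmetric partial sum is a difference of two of these.

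For polynomials, $S_nf=f$ eventually. So for every $f\in L_p$, the sequence $(S_nf-f)$ lies in the closure of the finitely supported sequences in $L_p(\ell_\infty)$. Such sequences tend to $0$ b.a.u. [JX, Lemma 6.2]. ∎

## 6. Endpoints

We keep the finite setting and the notation of §5, and take $p=3$. Then $q=r=3/2$ and $\Psi(g,\sigma)=c\,\tau(g+\sigma)^{3/2}$.

### Proof of Theorem B

For $X=(g,b,F)$ put $\mathsf m(X)=\tau g+\|F\|_2^2$. If $\|g\|_\infty\le R^2$, $\|F\|_\infty\le R$ and $e$ is a projection, then
$$\mathcal U(X)-\mathcal U(eXe)\lesssim R\,(\mathsf m(X)-\mathsf m(eXe)).\tag{20}$$
Indeed, each term of $\mathcal U(X)$ is a constant times $\|Z\|_3^3$, where $Z$ is $F$, $g^{1/2}$, $\mathbf B(g,b)^{1/2}$, or one of the columns $(g^{1/2},F)$ and $(g^{1/2},F^*)$. The corresponding term of $\mathcal U(eXe)$ comes from $Z'=e'Ze''$ for suitable projections $e',e''$. The singular values of $Z'$ are at most those of $Z$. So
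$$\|Z\|_3^3-\|Z'\|_3^3\le\tfrac32\|Z\|_\infty(\|Z\|_2^2-\|Z'\|_2^2),$$
which gives (20).

For $w\ge0$, Cuculescu's construction [Cu] gives decreasing projections $e_k$, each in the von Neumann algebra generated by $\mathbb E_0w,\dots,\mathbb E_kw$. They satisfy $e_k(\mathbb E_kw)e_k\le1$ and $\varphi(1-e_N)\le\|w\|_1$. Put $e=e_N$.

**Claim.** *Suppose $g+f^*f+ff^*\le w+2$. Suppose also that either $f=efe$, or $b_n=eb_ne$ for all $n$. Then*
$$\Big|\sum_n\varphi(b_nS_nf)\Big|\le C_K(\|g\|_1+\|f\|_2^2).\tag{21}$$

In either case, for $\omega\in\Omega_{k+1}$, compressing all the data by $e_k$ leaves $\Lambda_\omega$ unchanged. Apply (17) to the compressed data and regroup the sum. The left side of (21) is then at most a constant times
$$\sum_{k=1}^N\sum_{\omega\in\Omega_k}\int\big[\mathcal U(e_{k-1}X_\omega e_{k-1})-\mathcal U(e'_kX_\omega e'_k)\big],$$
where $e'_k=e_k$ for $k<N$ and $e'_N=0$.

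We have $e_{k-1}(\mathbb E_kw)e_{k-1}\le K$, because $\mathbb E_kw\le K\,\mathbb E_{k-1}w$. Also $g_\omega\le\mathbb E_kg$ and $|F_\omega|^2\le\mathbb E_k|f|^2$. So (20) applies with $R^2=K+2$, and we may replace $\mathcal U$ by $\mathsf m$. By Parseval's identity,
$$\sum_{\omega\in\Omega_{k+1}}\int\mathsf m(e_kX_\omega e_k)=\sum_{\omega\in\Omega_k}\int\mathsf m(e_kX_\omega e_k).$$
The sum therefore telescopes to $\sum_{\omega\in\Omega_0}\mathsf m(e_0X_\omega e_0)\le\|g\|_1+\|f\|_2^2$. This proves the claim.

**Part (i).** Take $b_n=f_n^*$, $g_n=|f_n|+|f_n^*|$ and $w=g$. Put $T=\sum_nS_nf_n$ and write $eTe=u|eTe|$. Apply the claim to $f=u1_{(2C_K,\infty)}(|eTe|)$, and let $d=\|f\|_2^2$. Since $S_n$ is self-adjoint,
$$2C_Kd\le\varphi(T^*f)\le C_K(\|g\|_1+d).$$
Thus $d\le\|g\|_1$. The support of $T-eTe$ has trace at most $2\varphi(1-e)$. Hence
$$\varphi(1_{(2C_K,\infty)}(|T|))\le3\|g\|_1=6\sum_n\|f_n\|_1.$$
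Scaling, density and the embedding $\gamma$ give (i).

**Part (ii).** Let $f$ be a polynomial, and take $N$ so large that every distinct partial sum occurs with $n<M_N$. Put $w=f^*f+ff^*$. For $\epsilon^4=1$ let
$$z_{n,\epsilon}=\operatorname{Re}(\epsilon\,e(S_nf)e)-C_Ke.$$
Suppose $y_{n,\epsilon}\ge0$ and $\sum y_{n,\epsilon}\le e$. The claim, with $b_n=\sum_\epsilon\epsilon y_{n,\epsilon}$ and $g_n=\sum_\epsilon y_{n,\epsilon}$, gives $\sum\varphi(y_{n,\epsilon}z_{n,\epsilon})\le C_K\|f\|_2^2$.

On self-adjoint $L_1$ families in the corner cut out by $e$, consider the continuous sublinear functional
$$(z_\iota)\mapsto\inf\{\varphi(a):a\ge0,\ a\ge z_\iota\text{ for all }\iota\}.$$
Every linear functional below it is given by such a family $(y_\iota)$. By the Hahn–Banach theorem, there is $a\ge0$ dominating all $z_{n,\epsilon}$ with $\varphi(a)\le2C_K\|f\|_2^2$. The projection $e'=e1_{[0,C_K]}(a)$ satisfies
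$$\sup_n\|e'(S_nf)e'\|_\infty\le4C_K,\qquad\varphi(1-e')\le4\|f\|_2^2.$$
For $\mathcal R$, run this argument inside $\gamma(\bigotimes_{k<N/2}\mathbb M_{m_k})$ with $N$ even. This algebra is invariant under all $S_n$, so the projections lie in $\gamma(\mathcal R)$.

For general $f\in L_2$, write $f=\sum_{l\ge0}f_l$, where the $f_l$ are polynomials as above and $\|f_l\|_2\le2\cdot4^{-l}\|f\|_2$. Apply the scaled estimate to $f_l$ at height $2^{-l-1}\lambda$, and let $e$ be the infimum of the resulting projections. This gives the stated inequality. It also gives $\|e(S_nf-f)e\|_\infty\to0$, since $S_nf_l=f_l$ eventually for each $l$. Taking $\lambda$ large proves b.a.u. convergence. ∎

### Proof of Theorem C

Let $\mathcal M=\mathbb C$ and $A_k=\{\max_{l\le k}\mathbb E_l|f|^2\le1\}$. Then $|G\setminus A_N|\le\|f\|_2^2$. We prove (21), with an absolute constant, whenever $g\le1_{A_N}$.

For $\omega\in\Omega_{k+1}$, the form $\Lambda_\omega$ vanishes off $A_k$ and is linear in $F_\omega$. On $A_k$ split
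$$F_\omega=1_{A_{k+1}}F_\omega+h_\omega,\qquad h_\omega=1_{A_k\setminus A_{k+1}}F_\omega.$$
Since $\sum_{\omega\in\Omega_{k+1}}|F_\omega|^2=\mathbb E_{k+1}|f|^2$, we have $\sum_k\sum_\omega\|h_\omega\|_2^2\le\|f\|_2^2$.

**The first part.** Its Fourier coefficients in $x_k$ are $F_{\omega_j}-\hat h_\omega(j)$. The function $\mathcal U$ is convex in $F$, with gradient $O(g+|F|^2)$. So on $A_k$, Proposition 6 bounds its contribution by a constant times
$$\mathbb E_k\,\mathcal U(1_{A_{k+1}}X_\omega)-\sum_j\mathcal U(X_{\omega_j})+C\sum_j(g_{\omega_j}+|F_{\omega_j}|^2)\,|\hat h_\omega(j)|.$$
The first two terms telescope to at most $\int_{A_N}\mathcal U(g,\sum_nb_n,f)\lesssim\|g\|_1+\|f\|_2^2$.

On $A_k\setminus A_{k+1}$ we have $|F_\omega|\le(\mathbb E_{k+1}|f|^2)^{1/2}\le\mathbb E_{k+1}|f|^2$. Hence
$$|\hat h_\omega(j)|\le\mathbb E_k(1_{A_k\setminus A_{k+1}}|f|^2).$$
Also $\sum_{\omega,j}(g_{\omega_j}+|F_{\omega_j}|^2)\le2$ on $A_k$. So the last terms contribute $O(\|f\|_2^2)$ in total.

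**The second part.** Write $(g_j,b_j)$ for the cyclic data of $\Lambda_\omega$. Subtracting $\bar b_j$ from $b_j$ does not change the form. The Carleson–Hunt inequality $\|\sup_n|S_nh|\|_{L_2(\mathbb T)}\le C\|h\|_2$ [C, H] transfers to $\mathbb Z_{m_k}$ by (15) and (16). So the contribution of $h_\omega$ is at most a constant times
$$\mathbb E_k|h_\omega|^2+\mathbb E_k\Big(\sum_j|b_j-\bar b_j|\Big)^2.$$
Let $\eta=\mathbb E_kg_\omega^2-\sum_jg_{\omega_j}^2$. It dominates both $\mathbb E_k\sum_{i\ne j}g_ig_j$ and $\sum_{i\ne j}\bar g_i\bar g_j$. Expanding the squares and using $|b_j|\le g_j$ gives
$$\begin{aligned}\mathbb E_k\Big(\sum_j|b_j-\bar b_j|\Big)^2&\le4\eta+\sum_j\big(\mathbb E_k|b_j|^2-|\bar b_j|^2\big)\\&\le5\eta+\mathbb E_k|b_\omega|^2-\sum_j|b_{\omega_j}|^2.\end{aligned}$$
These terms telescope to at most $6\|g\|_2^2\le6\|g\|_1$. This proves (21) with an absolute constant $C$.

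Finally, let $E=A_N\cap\{\max_n|S_nf|>2C\}$. Choose $b_n$ so that $\sum_n|b_n|=1_E$ and $\sum_nb_nS_nf=1_E\max_n|S_nf|$, and take $g_n=|b_n|$. Then (21) gives $|E|\le\|f\|_2^2$. Hence
$$|\{\max_n|S_nf|>2C\}|\le2\|f\|_2^2.$$
Scaling and the density of polynomials complete the proof. ∎
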